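\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newcommand{\Gb}{\boldsymbol G}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathbb I}
\newcommand{\kk}{\Bbbk}
\newcommand{\toba}{\mathfrak B}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\trid}{\triangleright}
\newcommand{\Oc}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\uno}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\PSL}{\mathbf{PSL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\PSU}{\mathbf{PSU}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\len}{length}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
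\newtheorem{theorem}{Theorem}[section]
\newtheorem{lema}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[theorem]{Remark}

\begin{document}

\title[Finite tensor categories over groups of Lie type]
{Finite tensor categories over finite simple groups of Lie type. Collapse over large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gb$ be a finite simple group of Lie type over a field with at least $q_0$ elements, where $q_0$ is an absolute constant. We show that if the Grothendieck ring of a finite tensor category is graded by $\Gb$, then so is the category. Thus the collapse of $\Gb$, conjectured for complex pointed Hopf algebras, extends to all finite-dimensional Hopf algebras in every characteristic. The main step is that any solution of the braid equation graded by a non-trivial conjugacy class of $\Gb$ has a Nichols algebra of exponential growth.
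\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The main result and the context}
A finite group $G$ \emph{collapses} if $\mathbb CG$ is the only finite-dimensional complex pointed Hopf algebra whose group of group-likes is $G$. It is conjectured that every non-abelian finite simple group collapses. Here is what has been established.

\begin{itemize}[leftmargin=*]\renewcommand{\labelitemi}{$\diamond$}
\item The alternating groups, and the sporadic groups other than $Fi_{22}$, $B$ and $M$, collapse \cite{AFGV,AFGV2}.

\item Groups of Lie type were studied class by class in the series \cite{ACG-I,ACG-IV,ACG-VII}. In \cite{ACG-IV}, the unipotent classes of the Chevalley and Steinberg groups other than $\PSL_n(q)$ and $\mathbf{PSp}_{2n}(q)$ were discarded, except for the transvections in $\PSU_n(2^m)$. The Suzuki and Ree groups collapse \cite{CC}.

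\item With the help of the results on solvable groups in \cite{AHV}, it is proved in \cite{AC} that the Chevalley groups collapse, except possibly $\PSL_2(q)$ with $q\equiv 3\bmod 4$. These groups and the Steinberg groups are listed there as open.
\end{itemize}

All these results rest on classification theorems for Nichols algebras of Yetter--Drinfeld modules over groups, so they are confined to the pointed case. We ask what happens for an arbitrary finite-dimensional Hopf algebra, or more generally for a finite tensor category $\cC$ over an algebraically closed field.

We say that \emph{the Grothendieck ring of $\cC$ is graded by $G$} if we are given a surjective map $\deg$ from the isomorphism classes of simple objects to $G$ such that, for $Y$ and $Z$ simple, all composition factors of $Y\ot Z$ have degree $\deg Y\deg Z$. Let $\cC_g$ be the full subcategory of objects all of whose composition factors have degree $g$.

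For instance, the comodules over a pointed Hopf algebra with group $G$ have Grothendieck ring $\mathbb ZG$. Over $\mathbb C$, the group $G$ collapses exactly when all these categories are the direct sum of the $\cC_g$. This fails for $\mathbb S_3$, $\mathbb S_4$ and $\mathbb S_5$, because of the Fomin--Kirillov algebras.

Below, a finite simple group of Lie type over $\F_q$ is a Chevalley, Steinberg, Suzuki or Ree group of any rank.

\begin{maintheorem}
There is an absolute constant $q_0$ with the following property. Let $\Gb$ be a finite simple group of Lie type over $\F_q$, $q\ge q_0$. Let $\cC$ be a finite tensor category over an algebraically closed field of any characteristic, whose Grothendieck ring is graded by $\Gb$. Then there are no extensions between simple objects of different degrees, that is,
\[\cC=\bigoplus_{g\in\Gb}\cC_g.\]
\end{maintheorem}

Nothing is assumed about $\cC_e$. In particular $\cC$ need not be pointed, nor integral, nor have the Chevalley property. The Main Theorem follows from a categorical version of the next result.

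\begin{theorem}\label{thm:growth}
There are absolute constants $q_0$ and $L$ with the following property. Let $\Gb$ be as above and let $\Oc\neq\{e\}$ be a conjugacy class of $\Gb$. Let $(V,c)$ be a finite-dimensional braided vector space over any field, such that
\begin{align*}
V&=\bigoplus_{x\in\Oc}V_x, & V_x&\ne0, & c(V_x\ot V_y)&=V_{xyx^{-1}}\ot V_x, & x,y&\in\Oc.
\end{align*}
Then $\dim\toba^n(V)\ge 2^{n/L}$ for all $n$.
\end{theorem}

Here the maps $V_x\ot V_y\to V_{xyx^{-1}}\ot V_x$ are arbitrary, subject only to the braid equation. They need not come from a rack cocycle or from a group action, and $c$ need not be rigid.

\subsection{The scheme of the proof and organization of the paper}
Notation and the facts that we quote are in \S\ref{sec:prelim}.

In \S\ref{sec:criterion} we prove a new criterion. Suppose that certain words of length $L$ in $\Oc$ have their product in a non-abelian subgroup $H$ and are generic in a precise sense. Then their iterated brackets give a Nichols algebra graded by $H$, as a subquotient of $\toba(V)$. The subgroup $H$ need not meet $\Oc$. The construction can be iterated inside $H$. Each step doubles the degree and essentially squares the number of summands, which gives exponential growth.

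In \S\ref{sec:large} we show that random words meet the criterion when $\Oc$ is not too small. In \S\ref{sec:small} the other classes are reduced to groups of relative rank one, and Theorem \ref{thm:growth} is proved. In \S\ref{sec:tensor} we attach a braided object to a finite tensor category and deduce the Main Theorem.

Several ideas have antecedents. Finding smaller Nichols algebras through iterated adjoint actions goes back to \cite{Ro,HS}. Passing from elements of higher degree to a Nichols algebra over a subgroup is done in \cite{AAHLRV}, by semisimplification in positive characteristic. The use of many mutually non-commuting summands recalls the criterion of type F \cite{ACG-I}, and unipotent classes were reduced to Levi quotients in \cite{ACG-IV}. The construction in \S\ref{sec:tensor} is a categorical form of the infinitesimal braiding of \cite{AS}; compare \cite{ACu}.

\subsection{Applications and perspectives}
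In the next statements $\Gb$ is as in the Main Theorem. The proofs are in \S\ref{subsec:applications}.

\begin{cor}\label{cor:hopf}
Let $A$ be a finite-dimensional Hopf algebra over an algebraically closed field. Suppose that the simple subcoalgebras of $A$ are given degrees in $\Gb$, surjectively, so that each simple subcoalgebra of a product $CD$ has degree $\deg C\deg D$. Then $A$ is a direct sum of subcoalgebras $A_g$, $g\in\Gb$, with $A_gA_h\subset A_{gh}$, where $A_g$ contains the simple subcoalgebras of degree $g$.
\end{cor}

\begin{cor}\label{cor:tannakian}
Let $\cD$ be a complex braided fusion category containing $\Rep\Gb$ as a Tannakian subcategory. If $V\in\cD$ and $\toba^n(V)=0$ for large $n$, then $V$ centralizes $\Rep\Gb$.
\end{cor}

The pointed case reads as follows. It covers $\PSL_2(q)$, the Steinberg groups and the class left open in \cite{ACG-IV}, whenever $q\ge q_0$.

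\begin{cor}\label{cor:pointed}
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item A complex finite tensor category whose simple objects are invertible and form the group $\Gb$ is semisimple. In particular $\Gb$ collapses.
\item Let $A$ be a pointed Hopf algebra over any field, with group $\Gb$, whose finitely generated subalgebras have subexponential growth. If $g\neq h$, then every $(g,h)$-skew-primitive element of $A$ is a multiple of $g-h$.
\end{enumerate}
\end{cor}

We do not compute $q_0$. We prove nothing for $q<q_0$, nor for alternating or sporadic groups, so the conjecture is not settled here in full. For some small fields a different method is needed; see Remark \ref{obs:limits}.

\section{Preliminaries}\label{sec:prelim}

We write $\I_n=\{1,\dots,n\}$. In a group, $x\trid y=xyx^{-1}$.

\subsection{Braided objects graded by racks}\label{subsec:braided}
We work in a $\kk$-linear abelian monoidal category, treated as strict, in which objects have finite length, $\ot$ is bilinear and exact in each variable, and the tensor product of two non-zero objects is non-zero. Examples are the finite-dimensional vector spaces over $\kk$ and all finite tensor categories.

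A \emph{braided object} is an object $V$ with an automorphism $c$ of $V\ot V$ satisfying the braid equation. Let $c_i$ be $c$ acting on the factors $i,i+1$ of $V^{\ot n}$. For $\pi\in\mathbb S_n$, let $T_\pi$ be the product of the $c_i$ along a reduced expression of $\pi$. We set
\[\Sym_n=\sum_{\pi\in\mathbb S_n}T_\pi,\qquad \toba^n(V)=\operatorname{Im}\Sym_n .\]
For vector spaces, $\toba^n(V)$ is the component of degree $n$ of the Nichols algebra.

Let $X$ be a finite rack. We say that $V$ is \emph{graded by $X$} if $V=\bigoplus_{x\in X}V_x$ and $c(V_x\ot V_y)=V_{x\trid y}\ot V_x$. For a word $w=(y_1,\dots,y_n)$ put $V_w=V_{y_1}\ot\dots\ot V_{y_n}$. Braids permute the $V_w$ through the Hurwitz action, in which $c_i$ replaces $(y_i,y_{i+1})$ by $(y_i\trid y_{i+1},y_i)$. In particular $T_\pi$ takes the letter $y_j$ to the position $\pi(j)$ and changes it into
\begin{equation}\label{eq:label}
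y_{i_1}\trid(y_{i_2}\trid\cdots(y_{i_s}\trid y_j)),
\end{equation}
where $i_1<\dots<i_s$ are the indices $i<j$ with $\pi(i)>\pi(j)$.

\begin{definition}
A finite rack $X$ \emph{strongly collapses with parameter $L$} if, for every braided object $V$ graded by $X$ with all $V_x\neq0$,
\[\len\toba^{2^iL}(V)\ge 2^{2^i}\qquad\text{for all } i\ge0.\]
\end{definition}

\begin{lema}\label{lem:flexible}
If a subrack $Z$ of $X$ projects onto a rack that strongly collapses with parameter $L$, then $X$ strongly collapses with parameter $L$.
\end{lema}

\begin{proof}
The summand $\bigoplus_{z\in Z}V_z$ is a braided object, and it is graded by any quotient of $Z$.
\end{proof}

\subsection{Brackets}\label{subsec:brackets}
Let $\Gamma$ be a finite group and $I$ a finite set, whose elements we call \emph{colours}. The group $\Gamma$ acts on $\Gamma\times I$ by $g\trid(h,i)=(ghg^{-1},i)$. For $y=(h,i)$ put $\bar y=h$. Any $\Gamma$-stable subset $X$ of $\Gamma\times I$ is a rack with $x\trid y=\bar x\trid y$. With one colour we get the unions of conjugacy classes.

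The \emph{degree} of a word $w=(y_1,\dots,y_n)$ is $\bar w=\bar y_1\cdots\bar y_n$. It is invariant under the Hurwitz action. Given a word $w=(t_1,\dots,t_k,a)$, a subset $S\subset\I_k$ and $j\in\I_k$, we set
\[t_S=\prod_{i\in S}\bar t_i\quad\text{(in increasing order)},\qquad
\mu_j=(\bar t_{j+1}\cdots\bar t_k\,\bar a)^{-1}\trid t_j,\]
\[\cA(w)=\{t_S\trid a: S\subset\I_k\},\qquad \cT(w)=\{t_j,\mu_j:j\in\I_k\}.\]
The iterated bracket is the endomorphism $b_n$ of $V^{\ot n}$ defined by
\[b_1=\id,\qquad b_n=(\id-c_{n-1}\cdots c_1)(\id\ot b_{n-1}).\]
The following is a form of a known identity, cf.\ \cite{Ro,HS}.

\begin{lema}\label{lem:bracket}
There are braids $\beta_S$, $S\subset\I_k$, with $\beta_\emptyset=1$, such that
\[\Sym_{k+1}b_{k+1}=(\Sym_k\ot\id)\sum_{S\subset\I_k}(-1)^{|S|}\beta_S,\]
and $\beta_S$ takes $(t_1,\dots,t_k,a)$ to a word with last letter $t_S\trid a$.
\end{lema}

\begin{proof}
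Put $n=k+1$ and $\gamma=c_{n-1}\cdots c_1$. Let
\[A_n=\sum_{i=0}^{n-1}c_i\cdots c_1,\qquad A'_n=\sum_{i=1}^{n}c_i\cdots c_{n-1},\]
where empty products are $1$. Then $\Sym_n=A_n(\id\ot\Sym_{n-1})=A'_n(\Sym_{n-1}\ot\id)$. Also $A_n=A_{n-1}+\gamma$, $A_n'=1+A'_{n-1}c_{n-1}$ and $(\Sym_{n-1}\ot\id)\gamma=\gamma(\id\ot\Sym_{n-1})$. Hence
\[\Sym_nb_n=(A_{n-1}-A'_{n-1}c_{n-1}\gamma)(\id\ot\Sym_{n-1}b_{n-1}).\]
By induction $\Sym_{n-1}b_{n-1}=(\Sym_{n-2}\ot\id)R_{n-1}$, where $R_{n-1}$ is the alternating sum of braids. Now
\[c_{n-1}\gamma(\id\ot\Sym_{n-2}\ot\id)=(\Sym_{n-2}\ot\id\ot\id)c_{n-1}\gamma,\]
so that
\[\Sym_nb_n=(\Sym_{n-1}\ot\id)(1-c_{n-1}\gamma)(\id\ot R_{n-1}).\]
Finally, $c_{n-1}\gamma$ takes a word $(t,\dots,y)$ to one ending in $t\trid y$.
\end{proof}

\subsection{Groups of Lie type}\label{subsec:lie}
We refer to \cite{Ca,MT} for the structure theory. Let $\Gb$ be a finite simple group of Lie type over $\F_q$, and let $r$ be the rank of the ambient algebraic group. For the Suzuki and Ree groups, $q$ is an odd power of $2$ or $3$. We have $|\Gb|\le q^{8r^2}$. We shall use the following results, in which $\kappa_1,\kappa_2>0$ are absolute constants and $q$ is large.

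\begin{enumerate}[leftmargin=*,label=\rm(F\arabic*)]
\item\label{F1} \cite{LaS} Every non-trivial irreducible complex character of $\Gb$ has degree at least $q^{\kappa_1r}$. Hence every non-trivial class has at least $q^{\kappa_1r}$ elements.

\item\label{F2} \cite[Theorem A]{LT} If $\chi$ is an irreducible character and $g$ lies in the class $\Oc$, then
$|\chi(g)|\le\chi(1)^{1-\kappa_2\log|\Oc|/\log|\Gb|}$.

\item\label{F3} \cite[Theorem 1.1]{LiS} The sum $\sum_{\chi\ne1}\chi(1)^{-2}$ tends to $0$ as $|\Gb|\to\infty$.

\item\label{F4} \cite{St} If a conjugacy class of a finite group is a transversal to a subgroup, then it generates a solvable group.
\end{enumerate}
From \ref{F1} and \ref{F2} we get, with $\kappa_3=\kappa_1^2\kappa_2/8$,
\begin{equation}\label{eq:ratio}
|\chi(g)|/\chi(1)\le q^{-\kappa_3}\qquad\text{for } \chi\ne1,\ g\neq e.
\end{equation}

\begin{obs}\label{obs:H}
The group $\Gb$ has a non-abelian subgroup of order at most $12$. Indeed, the Suzuki groups contain a dihedral group of order $10$. The others contain $\mathbf{SL}_2(q)$ or $\PSL_2(q)$, and hence one of $\mathbb S_3$, $Q_8$, $\mathbb A_4$.
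\end{obs}

\section{A criterion for exponential growth}\label{sec:criterion}

In this section $X\subset\Gamma\times I$ is as in \S\ref{subsec:brackets} and $V$ is a braided object graded by $X$.

\subsection{Blocks}\label{subsec:blocks}
Let $H\le\Gamma$, $L\ge2$, and let $\cA\subset X$ and $\cW\subset X^L$ be $H$-stable subsets such that
\begin{equation}\label{eq:blocks}
\bar w\in H,\qquad \cA(w)\subset\cA,\qquad \cT(w)\cap\cA=\emptyset\qquad\text{for all } w\in\cW.
\end{equation}
Put $U=\bigoplus_{w\in\cW}V_w$, let $\mathsf p:V^{\ot L}\to U$ be the projection, and define
\[\varphi=\mathsf p\,\Sym_Lb_L|_U:U\to U.\]
The cabled braiding of $V^{\ot L}$ takes $V_w\ot V_{w'}$ to $V_{\bar w\trid w'}\ot V_w$. So it restricts to a braiding of $U$, and it commutes with $\mathsf p\ot\mathsf p$ on words whose degrees are in $H$. It also commutes with $f\ot f$ when $f$ is a linear combination of braids. Therefore it commutes with $\varphi\ot\varphi$, and $U'=\varphi(U)$ is a braided object.

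\begin{prop}\label{prop:blocks}
For every $n$, $\toba^n(U')$ is a subquotient of $\toba^{nL}(V)$.
\end{prop}

\begin{proof}
Let $\Sym^U_n$ be the symmetrizer of $U$. It suffices to prove that
\begin{equation}\label{eq:key}
\mathsf p^{\ot n}\,\Sym_{nL}\,b_L^{\ot n}=\Sym_n^U\,\varphi^{\ot n}\qquad\text{on } U^{\ot n},
\end{equation}
since the image of the right-hand side is $\toba^n(U')$.

We have $\Sym_{nL}=\big(\sum_\pi T_\pi\big)\Sym_L^{\ot n}$, where $\pi$ runs over the $(L,\dots,L)$-shuffles. By Lemma \ref{lem:bracket}, $\Sym_Lb_L(U)$ is contained in the sum of the $V_z$ such that
\begin{equation}\label{eq:z}
\bar z\in H\quad\text{and the last letter of } z \text{ is in }\cA.
\end{equation}
Let $z_1,\dots,z_n$ be words of length $L$ satisfying \eqref{eq:z}. Suppose that $T_\pi$ takes their concatenation to a concatenation of $n$ words from $\cW$. We claim that $\pi$ permutes the $n$ blocks without breaking any of them.

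Let $(t_1,\dots,t_{L-1},a)\in\cW$ be the last word of the target, and say that $a$ comes from $z_m$. Assume that some $t_j$ does not come from $z_m$, and take $j$ maximal. Then $t_j$ comes from the last letter $y\in\cA$ of some $z_s$, $s\ne m$. By \eqref{eq:label}, the letters $t_{j+1},\dots,t_{L-1},a$ form an unchanged final segment of $z_m$. Again by \eqref{eq:label},
\[t_j=y\quad\text{if } s<m,\qquad t_j=(\bar t_{j+1}\cdots\bar t_{L-1}\bar a)\trid y\quad\text{if } s>m.\]
So $t_j\in\cA$ or $\mu_j\in\cA$, contradicting \eqref{eq:blocks}.

Thus $\pi$ moves the whole block $z_m$ to the end. This replaces $z_s$ by $\bar z_m\trid z_s$ for $s>m$, which preserves \eqref{eq:z}. The claim follows by induction on $n$.

The sum of the $T_\pi$ over the block permutations is the symmetrizer of the cabled braiding. It commutes with $\mathsf p^{\ot n}$ on the words at hand, and \eqref{eq:key} follows.
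\end{proof}

\subsection{Iteration}
Let $H$ be a non-abelian finite group. We say that a braided object $U$ graded by $H\times I$ is \emph{$m$-rich} if there are pairwise disjoint subsets $I_h\subset I$, for $h\in H-Z(H)$, such that $|I_h|\ge m$ and $U_{(h,i)}\ne0$ for all $i\in I_h$.

\begin{lema}\label{lem:doubling}
If $U$ is $2m$-rich, then there is an $m^2$-rich braided object $U'$ such that $\toba^n(U')$ is a subquotient of $\toba^{2n}(U)$ for all $n$.
\end{lema}

\begin{proof}
Write $I=I'\amalg I''$ so that both $I'_h=I_h\cap I'$ and $I_h''=I_h\cap I''$ have at least $m$ elements for all $h$. Apply Proposition \ref{prop:blocks} to $U$, with
\[\Gamma=H,\qquad L=2,\qquad \cA=H\times I'',\qquad \cW=(H\times I')\times\cA.\]
Condition \eqref{eq:blocks} holds because conjugation preserves colours. Here $\varphi=\id-c^2$, and $c^2$ takes the word $w$ to $\bar w\trid w$. So $\varphi$ preserves the degree of a word and its pair of colours. Thus $U'$ is graded by $H\times(I'\times I'')$.

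Given $h\in H-Z(H)$, choose $g\in H$ not commuting with $h$. Then $g$ and $g^{-1}h$ are not central. For $(i,j)\in I'_g\times I''_{g^{-1}h}$, the word $w=((g,i),(g^{-1}h,j))$ has degree $h$, and $h\trid w\ne w$. So the component $U_w\to U_w$ of $\varphi$ is the identity, and $U'_{(h,(i,j))}\neq0$. The sets $I'_g\times I''_{g^{-1}h}$ attached to different $h$ are disjoint, and each has at least $m^2$ elements.
\end{proof}

\subsection{The criterion}
Let $\Oc$ be a conjugacy class of $\Gamma$ and $H\le\Gamma$.

\begin{definition}\label{def:generic}
A word $w=(t_1,\dots,t_k,a)$ in $\Oc$ is \emph{$H$-generic} if
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item\label{gen-a} $t_S\trid a\ne a$ for every non-empty $S\subset\I_k$;
\item\label{gen-b} $(t_i\cdots t_{j-1})\trid t_j\ne t_i$ for $1\le i<j\le k$;
\item\label{gen-c} $\cT(w)$ does not meet $H\trid\cA(w)$.
\end{enumerate}
Two words $w,w'$ are \emph{$H$-independent} if $\cA(w)\cup\cT(w)$ does not meet $H\trid\cA(w')$, and the same holds with $w$ and $w'$ interchanged.
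\end{definition}

\begin{theorem}\label{thm:criterion}
Let $H\le\Gamma$ be non-abelian. Suppose that $(w_i)_{i\in I}$ is a family of pairwise $H$-independent, $H$-generic words of length $L$ in $\Oc$, with degrees in $H$. If each non-central element of $H$ is the degree of at least $8$ of them, then $\Oc$ strongly collapses with parameter $L$.
\end{theorem}

\begin{proof}
Let $V$ be graded by $\Oc$ with all $V_x\ne0$. Put $\cA_i=H\trid\cA(w_i)$ and $\cW_i=H\trid w_i$. The unions $\cA=\bigcup_i\cA_i$ and $\cW=\bigcup_i\cW_i$ satisfy \eqref{eq:blocks}, and the $\cA_i$ are pairwise disjoint. By Lemma \ref{lem:bracket}, looking at last letters, $\varphi$ preserves each $\bigoplus_{w\in\cW_i}V_w$. It also preserves degrees. Hence $U'$ is graded by $H\times I$.

We compute the component $V_{w_i}\to V_{w_i}$ of $\varphi$ with Lemma \ref{lem:bracket}. By \ref{gen-a}, only $S=\emptyset$ contributes. Let $\pi\in\mathbb S_{L-1}$, $\pi\ne1$, and let $l$ be the first position that it moves. By \eqref{eq:label}, $T_\pi$ puts $(t_l\cdots t_{j-1})\trid t_j$ in position $l$, for some $j>l$. So by \ref{gen-b} only $\pi=1$ contributes, and the component is the identity. Therefore $U'$ is $8$-rich.

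Let $m_s=4\cdot2^{2^s}$, so that $m_0=8$ and $m_{s+1}=(m_s/2)^2$. By Proposition \ref{prop:blocks} and $s$ applications of Lemma \ref{lem:doubling}, $\toba^{2^sL}(V)$ has an $m_s$-rich subquotient. Its length is at least $m_s$.
\end{proof}

\begin{obs}\label{obs:limits}
If $w$ is generic, then $t_k$ and $a$ do not commute and $t_kat_k\ne at_ka$, since $t_k\trid a$ differs from both $a$ and $\mu_k=a^{-1}\trid t_k$. So the criterion does not apply to classes of $3$-transpositions, such as the transvections in $\PSU_n(2)$ or $\mathbf{Sp}_{2n}(2)$.
\end{obs}

\section{Large classes}\label{sec:large}

Let $\epsilon=\min\{\kappa_1/64,1/160\}$. We say that $\Oc$ is a \emph{large class over $\F_q$} in either of these cases:
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item $\Oc$ is a class of a finite simple group $\Gb$ of Lie type over $\F_q$, and $|\Oc|\ge|\Gb|^\epsilon$; we put $\Gamma=\Gb$.
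\item $q$ is odd, $\Gb=\PSL_2(q)$, and $\Oc$ is a class of $\Gamma=\PGL_2(q)$ not contained in $\Gb$.
\end{enumerate}
In both cases $\Oc$ is a single $\Gb$-orbit, it generates $\Gamma$, and $Z(\Gamma)$ is trivial. By \ref{F1}, every non-trivial class is large when $r\le8$ and $q$ is large. Here is the main result of this section.

\begin{prop}\label{prop:large}
There are absolute constants $q_0$ and $L$ such that every large class over $\F_q$, $q\ge q_0$, strongly collapses with parameter $L$.
\end{prop}

Throughout the section, $o(1)$ denotes a quantity that tends to $0$ as $q\to\infty$, uniformly in $\Gb$ and $\Oc$. Notice that $1/|\Oc|=o(1)$.

\subsection{Products of random elements}
Fix an even integer $N\ge4$ with $\kappa_2\epsilon N\ge4$, and put $L=4N^2$.

\begin{lema}\label{lem:mixing}
The product of $N$ independent uniform elements of $\Oc$ takes each value in $\Gb$ with probability $(1+o(1))/|\Gb|$.
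\end{lema}

\begin{proof}
Let $x\in\Oc$. The probability of the value $g$ is
\[\frac1{|\Gamma|}\sum_{\chi}\chi(1)\Big(\frac{\chi(x)}{\chi(1)}\Big)^N\overline{\chi(g)},\]
where $\chi$ runs over the irreducible characters of $\Gamma$. The linear characters contribute $1/|\Gb|$. The others contribute at most $|\Gamma|^{-1}\sum\chi(1)^2|\chi(x)/\chi(1)|^N$ in absolute value. In case (i) the last sum is $o(1)$ by \ref{F2} and \ref{F3}. In case (ii) there are $q$ non-linear characters, with $\chi(1)\ge q-1$ and $|\chi(x)|\le2$, and the sum is again $o(1)$.
\end{proof}

For $h_0\in\Gb$, let $P_{h_0}$ be the uniform distribution on the words in $\Oc^L$ of degree $h_0$. It is invariant under the Hurwitz action.

\begin{lema}\label{lem:density}
Let $q$ be large and let $J\subset\I_L$, $|J|=N$. Under $P_{h_0}$, the joint distribution of the letters outside $J$ is at most twice the uniform distribution on $\Oc^{L-N}$.
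\end{lema}

\begin{proof}
Take a uniform word in $\Oc^L$ and fix its letters outside $J$. Moving these to the right, we write its degree as a product of $N$ independent uniform elements of $\Oc$ times a fixed element of $\Gb$. So the degree is $h_0$ with conditional probability $(1+o(1))/|\Gb|$, whatever letters were fixed. Now apply Bayes' rule.
\end{proof}

\subsection{Equations}
An \emph{equation of length $\ell$} in the variables $y_1,\dots,y_m\in\Oc$ is a condition $u=e$, where $u$ is a product of constants from $\Gamma$ and at most $\ell$ factors $y_i^{\pm1}$. It is an \emph{identity} if all of $\Oc^m$ satisfies it. The next lemma is an estimate of Schwartz--Zippel type that is uniform in the rank.

\begin{lema}\label{lem:SZ}
Fix $\ell$ and $m$. An equation of length $\ell$ in $m$ variables that is not an identity holds for a proportion $o(1)$ of $\Oc^m$.
\end{lema}

\begin{proof}
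Start from a non-solution and replace its coordinates by random ones, one at a time. This reduces the claim to $m=1$.

Realize $\Gamma$ inside the adjoint algebraic group, acting on its Lie algebra. There is an injective homomorphism $z:(\F_q,+)\to\Gb$ such that the matrix entries of $z(s)^{\pm1}$ are polynomials in $s$ of degree at most $C\sqrt q$, with $C$ absolute. Indeed, for Chevalley and Steinberg groups take $z(s)=x_\alpha(\zeta s)$, where $\alpha$ is the highest root and $\zeta$ is a suitable constant. For Suzuki and Ree groups take $z(s)=x_\alpha(\pm s)x_\beta(\pm s^\theta)$, for suitable roots $\alpha,\beta$ and a power $\theta\le\sqrt{3q}$ of the characteristic \cite[Chapter 13]{Ca}.

Fix $x\in\Oc$. Let $E=\{g\in\Gb:u(g\trid x)\ne e\}$ and $\nu=|E|/|\Gb|>0$. Consider the random step $g\mapsto (g'\trid z(s))\,g$, with $g'\in\Gb$ and $s\in\F_q^\times$ uniform.

For fixed $g\in E$ and $g'$, the entries of $u$ at the new point are polynomials in $s$ of degree at most $2\ell C\sqrt q$. At $s=0$ they are not those of the identity matrix. So a step from $E$ stays in $E$ with probability at least $1-2\ell C\sqrt q/(q-1)$.

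On the other hand, the step is invariant under conjugation. By \eqref{eq:ratio}, its transition operator has norm at most $q^{-\kappa_3}$ on the functions of mean zero. Pairing the indicator function of $E$ with its image, we get
\[\nu\Big(1-\frac{2\ell C\sqrt q}{q-1}\Big)\le\nu^2+q^{-\kappa_3}\nu .\]
Hence $1-\nu=o(1)$.
\end{proof}

\subsection{Generic words}
Let $H\le\Gb$ be a non-abelian subgroup of order at most $12$, see Remark \ref{obs:H}.

\begin{lema}\label{lem:generic}
Let $e\ne h_0\in H$. Under $P_{h_0}$, a word is $H$-generic with probability $1-o(1)$.
\end{lema}

\begin{proof}
Write the word as $(t_1,\dots,t_k,a)$, with $k=L-1$. Definition \ref{def:generic} excludes a bounded number of equalities, so it is enough to show that each of them has probability $o(1)$.

For \ref{gen-b}, the elements $(t_i\cdots t_{j-1})\trid t_j$ and $t_i$ are two letters of a Hurwitz transform of the word. By Lemma \ref{lem:density}, they are equal with probability at most $2/|\Oc|$.

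For \ref{gen-a} and \ref{gen-c}, fix $S\subset\I_k$ and $j\in\I_k$. There is a set $J\subset\I_k$ of $N$ positions, all on the same side of $j$, of one of these two types:
\begin{enumerate}[leftmargin=*,label=\rm(\arabic*)]
\item $J\cap S=\emptyset$;
\item $J$ is an interval contained in $S$.
\end{enumerate}
Indeed, if at least $2N-1$ positions lie outside $S\cup\{j\}$, then we find $J$ of type (1). Otherwise $S-\{j\}$ is a union of at most $2N$ intervals and has at least $k-2N+1>2N(N-1)$ elements, and we find $J$ of type (2).

For words of degree $h_0$, the element $t_S\trid a$ equals an expression $\xi$ in the letters outside $J$. In type (1), take $\xi=t_S\trid a$. In type (2), take
\[\xi=\big(t_{S'}\,P^{-1}h_0\,Q^{-1}\,t_{S''}\big)\trid a.\]
Here $P$ is the product of the letters before $J$, $Q$ is the product of the letters after $J$, including $a$, and $S'$, $S''$ are the parts of $S$ before and after $J$.

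Likewise, each of $t_j$ and $\mu_j$ equals an expression $\tau$ in the letters outside $J$. If $J$ is to the left of $j$, we use the definition of $\mu_j$. If $J$ is to the right of $j$, we use $\mu_j=(h_0^{-1}t_1\cdots t_{j-1})\trid t_j$.

By Lemmata \ref{lem:density} and \ref{lem:SZ}, it remains to see that none of the following equations in the letters outside $J$ is an identity.

\smallbreak
\emph{The equation $\xi=a$, where $j\in S$.} In type (1), set all variables other than $t_j$ equal to $a$. The equation then says that $t_j$ commutes with $a$. In type (2), set all variables equal to $a$. It then says that $h_0$ commutes with $a$. Neither is an identity, because $\Oc$ generates $\Gamma$ and $Z(\Gamma)$ is trivial.

\smallbreak
\emph{The equation $h\trid\xi=\tau$, where $h\in H$ and $J$ is to the right of $j$.} Fix the values of $t_1,\dots,t_j$ in type (1), or of all letters before $J$ in type (2). Set the remaining variables equal to $a$. Then $\tau$ is constant, while $\xi=g\trid a$ for a constant $g$. So the equation fails for some $a$.

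\smallbreak
\emph{The equation $h\trid\xi=\tau$, where $h\in H$ and $J$ is to the left of $j$.} Fix $a$, put $t=t_j$, and set all other variables equal to $a$. Then $\tau$ is the conjugate of $t$ by a fixed power of $a$, so it is an injective function of $t$.

In type (1), $\xi$ depends only on $t\trid a$. In type (2), $\xi$ is the conjugate by a constant of either $t^{-1}\trid a$ or $(t^{-1}a^nt)\trid a=(t^{-1}\trid a)^n\trid a$, for some integer $n$. So it depends only on $t^{-1}\trid a$.

If the equation were an identity, one of the maps $t\mapsto t^{\pm1}\trid a$ would be injective on $\Oc$. Then $\Oc$ or $\Oc^{-1}$ would be a transversal to the centralizer of $a$ in $\Gamma$. This contradicts \ref{F4}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
For each non-central $h_0\in H$, choose $8$ words according to $P_{h_0}$, all choices being independent. There are at most $96$ words. By Lemma \ref{lem:generic}, all are $H$-generic with probability $1-o(1)$.

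Each of $t_j$, $\mu_j$ and $t_S\trid a$ is a letter in a given position of a given Hurwitz transform of the word; for $t_S\trid a$ see Lemma \ref{lem:bracket}. By Lemma \ref{lem:density}, it takes any prescribed value with probability at most $2/|\Oc|$. Hence the words are pairwise $H$-independent with probability $1-o(1)$. For large $q$, Theorem \ref{thm:criterion} applies.
\end{proof}

\section{Small classes}\label{sec:small}

We keep the constants of Proposition \ref{prop:large}, enlarging $q_0$ so that \ref{F1} holds.

\begin{theorem}\label{thm:classes}
Every non-trivial conjugacy class $\Oc$ of a finite simple group $\Gb$ of Lie type over $\F_q$, $q\ge q_0$, strongly collapses with parameter $L$.
\end{theorem}

We may assume that $\Oc$ is not large. Then $r\ge9$, so $\Gb=\G^F/Z(\G^F)$, where $\G$ is simply connected of classical type and $F$ is a Frobenius map for an $\F_q$-structure. Let $x\in\G^F$ lift an element of $\Oc$.

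\begin{obs}\label{obs:section}
Suppose that $x$ normalizes subgroups $M_0\lhd M$ of $\G^F$ such that $\Gb_1=M/M_0$ is non-abelian simple, and let $x_1$ be the induced automorphism of $\Gb_1$. The $M$-orbit of the image of $x$ is a subrack of $\Oc$. It projects onto the $\Gb_1$-orbit of $x_1$ in $\operatorname{Aut}\Gb_1$. By Lemma \ref{lem:flexible} and Proposition \ref{prop:large}, it is enough to arrange that the latter is a large class over some $\F_{q^d}$.
\end{obs}

\subsection{Non-semisimple classes}

\begin{lema}\label{lem:nonss}
If $x$ is not semisimple, then Remark \ref{obs:section} applies.
\end{lema}

\begin{proof}
Let $x=su$ be the Jordan decomposition, $u\ne e$. The centralizer $\mathbb K$ of $s$ is connected and reductive. Fix an $F$-stable Borel subgroup of $\mathbb K$, with unipotent radical $\mathbb U$, and an $F$-stable maximal torus in it. The set $\Omega$ of $\mathbb K^F$-conjugates of $u$ that lie in $\mathbb U$ is not empty.

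For each $F$-orbit $\Pi$ of simple roots of $\mathbb K$, let $\mathbb P_\Pi$ be the standard parabolic subgroup and $\mathbb V_\Pi$ its unipotent radical. Let $\dot s_\Pi\in\mathbb P_\Pi^F$ represent the longest element of the Weyl group of $\Pi$.

Assume that $\Omega\subset\mathbb V_\Pi$ for all $\Pi$. Since $\dot s_\Pi$ normalizes $\mathbb V_\Pi\subset\mathbb U$, the set $\Omega$ is stable under all the $\dot s_\Pi$. Then it is stable under a representative of the longest element of the Weyl group of $\mathbb K$. So $\Omega$ lies in the intersection of $\mathbb U$ with its opposite, which is trivial. This is a contradiction.

Thus, after conjugation, $u\in\mathbb U-\mathbb V_\Pi$ for some $\Pi$. Let $M$ be the subgroup generated by the unipotent elements of $\mathbb P_\Pi^F$. It has a quotient $\Gb_1$ isomorphic to $\PSL_2(q^d)$ or $\PSU_3(q^d)$, in which the image of $u$ is not trivial. As $s$ centralizes $M$, the automorphism $x_1$ is conjugation by this image. Its class is large because the rank is at most $2$.
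\end{proof}

\subsection{Semisimple classes}

\begin{lema}\label{lem:ss}
If $x$ is semisimple, then Remark \ref{obs:section} applies.
\end{lema}

\begin{proof}
Let $\mathbb K$ be the centralizer of $x$ and let $\mathbb T$ be an $F$-stable maximal torus of $\mathbb K$. Write the root system $\Phi$ of $\G$ in the standard coordinates $\varepsilon_1,\dots,\varepsilon_n$, where $n=r+1$ in type $A$ and $n=r$ otherwise. The root system of $\mathbb K$ is $\Phi_x=\{\alpha\in\Phi:\alpha(x)=1\}$.

The order of $Z(\G^F)$ is prime to $q$. So, comparing the orders of the Sylow subgroups of $\G^F$ and $\mathbb K^F$ in the defining characteristic, we get $|\Oc|\ge q^{|\Phi-\Phi_x|/2}$. Since $\Oc$ is not large, fewer than $n^2/20$ positive roots lie outside $\Phi_x$.

Say that $i,j\in\I_n$ are equivalent if $i=j$ or $\varepsilon_i-\varepsilon_j\in\Phi_x$. By the last count, there is an equivalence class $\Lambda$ with $|\Lambda|>9n/10$. In types $B$, $C$, $D$, the roots $\varepsilon_i+\varepsilon_j$ with $i\neq j$ in $\Lambda$ all take the same value on $x$. By the same count, this value is $1$. Hence the Weyl group $W_x$ of $\mathbb K$ contains all permutations of $\Lambda$. In types $B$, $C$, $D$ it also contains all even sign changes on $\Lambda$.

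The map $F$ permutes the roots through an automorphism $\phi$ of $\Phi$. In type $A$, $\phi$ is a permutation of the coordinates up to a global sign. In the other types it is a signed permutation. It preserves $\Phi_x$, and so it preserves $\Lambda$, because $|\Lambda|>n/2$. By changing the $F$-stable maximal torus of $\mathbb K$, we may replace $\phi$ by $w\phi$ for any $w\in W_x$. This does not change the values $\alpha(x)$.

\smallbreak
\emph{Assume that $\Lambda\ne\I_n$.} Let $(j_1,\dots,j_d)$ be a cycle of $\phi$ on the coordinates outside $\Lambda$, so that $d<n/10$. Choose distinct $i_1,\dots,i_d\in\Lambda$. We may arrange that $\phi$ acts on $\varepsilon_{i_1},\dots,\varepsilon_{i_d}$ exactly as it does on $\varepsilon_{j_1},\dots,\varepsilon_{j_d}$. If necessary, one more coordinate in $\Lambda$ is used to adjust the parity of the sign changes. Then $\phi$ permutes the roots $\alpha_l=\varepsilon_{j_l}-\varepsilon_{i_l}$, $l\in\I_d$, cyclically up to sign. They are pairwise strongly orthogonal, and $\alpha_1(x)\ne1$.

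\smallbreak
\emph{Assume that $\Lambda=\I_n$.} Since $x$ is not central, $\Phi$ has type $B$ and $\varepsilon_1(x)=-1$. We may arrange that $\phi(\varepsilon_1)=\pm\varepsilon_1$. Put $d=1$ and $\alpha_1=\varepsilon_1$.

\smallbreak
In both cases, the root subgroups of the $\pm\alpha_l$ generate an $F$-stable subgroup of type $A_1^d$, whose factors are permuted transitively by $F$. Let $M$ be generated by its $F$-fixed unipotent elements. Then $\Gb_1=M/Z(M)\simeq\PSL_2(q^d)$. The element $x\in\mathbb T^F$ acts on $\Gb_1$ as an element of $\PGL_2(q^d)$, which is not trivial because $\alpha_1(x)\neq1$. Its $\Gb_1$-orbit is a large class over $\F_{q^d}$.
\end{proof}

Theorem \ref{thm:classes} follows from Lemmata \ref{lem:nonss} and \ref{lem:ss}.

\begin{proof}[Proof of Theorem \ref{thm:growth}]
The algebra $\toba(V)$ is generated in degree one, so $d_n=\dim\toba^n(V)$ satisfies $d_{m+n}\le d_md_n$. Hence $\inf_n d_n^{1/n}=\lim_n d_n^{1/n}$. By Theorem \ref{thm:classes}, this limit is at least $2^{1/L}$.
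\end{proof}

\section{Finite tensor categories}\label{sec:tensor}

Let $\cC$ be a finite tensor category \cite{EGNO} whose Grothendieck ring is graded by a finite group $G$. Let $\cC'=\bigoplus_{g}\cC_g$ be the full subcategory of direct sums of objects of the $\cC_g$. It contains the semisimple objects, and it is closed under subquotients, tensor products and duals. For $Y,Z\in\cC'$ put
\[E(Y,Z)=\bigoplus_{g\ne h}\Ext^1_{\cC}(Y_g,Z_h).\]
Then $\cC=\cC'$ if and only if $E=0$. Tensoring on either side with an object of $\cC'$ takes elements of $E$ to elements of $E$.

\subsection{The infinitesimal braiding}
Let $g\ne e$. Since $\Hom(Y,\uno)=0$ for all $Y\in\cC_g$, the functor $\Ext^1_\cC(-,\uno)$ is left exact on the finite abelian category $\cC_g$. So it is represented by an object $V_g\in\cC_g$. Put $V=\bigoplus_{g\ne e}V_g$ and let $\eta\in E(V,\uno)$ be the universal class.

By rigidity, pulling back $\eta\ot Z$ and $Z\ot\eta$ gives natural bijections
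\begin{equation}\label{eq:represent}
\Hom(Y,V\ot Z)\simeq E(Y,Z)\simeq\Hom(Y,Z\ot V),\qquad Y,Z\in\cC'.
\end{equation}
In particular $V=0$ if and only if $E=0$. By the Yoneda lemma, there is a unique isomorphism $\sigma_Z:Z\ot V\to V\ot Z$ such that
\[(\eta\ot Z)\circ\sigma_Z=Z\ot\eta.\]
By uniqueness, $\sigma_Z$ is natural in $Z$ and $\sigma_{Z\ot Z'}=(\sigma_Z\ot\id)(\id\ot\sigma_{Z'})$. Hence $c=\sigma_V$ satisfies the braid equation.

If $Z\in\cC_h$, then comparing degrees gives
\[\sigma_Z(Z\ot V_g)=V_{hgh^{-1}}\ot Z.\]
As all $\cC_h$ are non-zero, the set $\{g:V_g\ne0\}$ is a union of non-trivial conjugacy classes, and $(V,c)$ is a braided object graded by it.

\begin{prop}\label{prop:vanishing}
$\toba^n(V)=0$ for all large $n$.
\end{prop}

\begin{proof}
Consider objects $M\in\cC$ with a finite filtration $0=M_{-1}\subset M_0\subset M_1\subset\cdots$ such that all $\gr_iM$ are in $\cC'$. The extension $M_i/M_{i-2}$ has a class in $\Ext^1(\gr_iM,\gr_{i-1}M)$. By \eqref{eq:represent}, its component in $E$ corresponds to a morphism
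\[\delta:\gr_iM\to V\ot\gr_{i-1}M.\]
These morphisms are natural with respect to filtered maps. Iterating them, we get $\delta^{[n]}:\gr_nM\to V^{\ot n}\ot\gr_0M$.

\smallbreak
\emph{Step 1. If $n$ is at least the Loewy length of $M$, then $\delta^{[n]}=0$.} Define a second filtration by letting $M_i'/M'_{i-1}$ be the largest subobject of $M/M'_{i-1}$ that lies in $\cC'$. By induction on $i$, $M'_i$ contains both $M_i$ and the $(i+1)$-st term of the socle series. So the identity is a filtered map from the first filtration to the second. It is injective on $\gr_0$, and $M'_n/M'_{n-1}=0$. The claim follows by naturality.

\smallbreak
\emph{Step 2. Tensor products.} Give $M\ot\widetilde M$ the product filtration. On the summand $\gr_iM\ot\gr_j\widetilde M$, the extension class is the sum of the class of $M$ tensored with $\gr_j\widetilde M$ and the class of $\widetilde M$ tensored with $\gr_iM$. By the definition of $\sigma$, on this summand
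\begin{equation}\label{eq:leibniz}
\delta=\delta\ot\id+(\sigma_{\gr_iM}\ot\id)(\id\ot\delta).
\end{equation}

\smallbreak
\emph{Step 3. The symmetrizer.} Let $0\to\uno\to P\to V\to0$ be the extension with class $\eta$. Filter it so that $\gr_0P=\uno$ and $\gr_1P=V$; then $\delta=\id_V$. The object $\gr_mP^{\ot n}$ is a sum of copies of $V^{\ot m}$, indexed by the subsets of $\I_n$ with $m$ elements.

By \eqref{eq:leibniz}, on each copy $\delta$ has the components $c_1c_2\cdots c_{i-1}$, $i\in\I_m$. The $i$-th one takes values in $V$ tensored with the copy indexed by the subset with its $i$-th element removed. Since $\Sym_m=(\id\ot\Sym_{m-1})\sum_ic_1\cdots c_{i-1}$, we conclude that $\delta^{[n]}=\Sym_n$ on $\gr_nP^{\ot n}=V^{\ot n}$.

The Loewy lengths of the objects of $\cC$ are bounded, as $\cC$ is finite. By Step 1, $\Sym_n=0$ for large $n$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
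If $\cC\ne\cC'$, then $V\ne0$. So there is a non-trivial class $\Oc$ of $\Gb$ with $V_g\neq0$ for all $g\in\Oc$. By Theorem \ref{thm:classes}, $\toba^n(V)\ne0$ for infinitely many $n$. This contradicts Proposition \ref{prop:vanishing}.
\end{proof}

\subsection{Proofs of the applications}\label{subsec:applications}

\begin{proof}[Proof of Corollary \ref{cor:hopf}]
The hypothesis says that the Grothendieck ring of the category $\cC$ of finite-dimensional $A$-comodules is graded by $\Gb$. Let $A_g$ be the span of the matrix coefficients of the objects of $\cC_g$, and apply the Main Theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tannakian}]
By \cite[\S4.4]{DGNO}, $\cD$ is the equivariantization of a braided $\Gb$-crossed fusion category, and the centralizer of $\Rep\Gb$ consists of the objects that lie over the trivial component. The forgetful tensor functor sends $V$ to an object $\bigoplus_gV_g$, and it sends the braiding of $V$ to a map taking $V_g\ot V_h$ to $V_{ghg^{-1}}\ot V_g$. The set $\{g:V_g\ne0\}$ is stable under conjugation, by equivariance. By Theorem \ref{thm:classes}, $V_g=0$ for all $g\ne e$.
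\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pointed}]
(a) By the Main Theorem, there are no extensions between non-isomorphic simple objects. If $Y$ is invertible, then $\Ext^1(Y,Y)\simeq\Ext^1(\uno,\uno)$, which vanishes in characteristic zero \cite[Theorem 2.17]{EO}.

(b) Otherwise, the infinitesimal braiding of $A$ contains a finite-dimensional Yetter--Drinfeld submodule $W$ supported on a non-trivial class. Then $\toba(W)$ is a subalgebra of the graded algebra of $A$ for the coradical filtration \cite{AS}. By Theorem \ref{thm:growth}, liftings of a basis of $W$ generate a subalgebra of $A$ of exponential growth.
\end{proof}

\end{document}
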